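\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A note on the Gouv\^ea--Mazur conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p\geq5$ and any tame level. We show that the slopes at most $h$ of modular forms depend only on the weight modulo $(p-1)p^m$, where $m=O(h\cdot3^{\log^*h})$ and $\log^*$ is the iterated logarithm. Outside a set of weights of arbitrarily small density we obtain the conjectured bound $m=O(h)$. Nothing is assumed about residual Galois representations.
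\end{abstract}

\maketitle

\section{Introduction}

The slopes of a space of modular forms are the $p$-adic valuations of the eigenvalues of $U_p$. Gouv\^ea and Mazur \cite{GM} predicted that the slopes $\leq h$ depend only on the weight modulo $(p-1)p^m$ once $m\geq h$. Coleman \cite{Col97} proved that some $m$ works, and Wan \cite{Wan} that one can take $m=O(h^2)$. Buzzard and Calegari \cite{BC} disproved the original prediction. In its present form \cite[Conjecture 1.18]{LTXZ2}, the conjecture asks for an $m$ which is \textit{linear} in $h$.

Fix $p\geq5$, an integer $N$ prime to $p$ and a character $\chi$ modulo $N$. Say that two weights $k,k'\geq2$ \textit{agree up to $h$} if the overconvergent cusp forms of tame level $N$ and character $\chi$ have the same slopes $\leq h$, with multiplicity, in these weights. For $k>h+1$ these are the slopes $\leq h$ of $S_k(\Gamma_0(Np),\chi)$, by \cite{Col96}. Let $\log^*h$ be the number of logarithms needed to bring $h$ down to at most $1$.

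\begin{thm}[Corollary \ref{final}]\label{main}
Let $h\geq1$ and $k\equiv k'\bmod(p-1)p^m$.
\begin{enumerate}
\item There is $C=C(p,N)$ such that $k,k'$ agree up to $h$ whenever $m\geq Ch\cdot3^{\log^*h}$.
\item For every $\delta>0$ there are $C_\delta=C(p,N,\delta)$ and a set $W_\delta$ of weights of lower density at least $1-\delta$, both independent of $h$, such that $k,k'$ agree up to $h$ whenever $k\in W_\delta$ and $m\geq C_\delta h$.
\end{enumerate}
\end{thm}

Part (2) is the conjecture for most weights. Part (1) falls short of the full conjecture by the factor $3^{\log^*h}$, which grows more slowly than every fixed iterate of the logarithm. We do not treat $p=2,3$.

To our knowledge, Wan's bound was the best published one for general $(p,N)$. A linear bound was obtained by Liu--Truong--Xiao--Zhao \cite{LTXZ2}, using work of Ren \cite{Ren}, when $p\geq11$ and the residual representation is absolutely irreducible, but reducible and very generic at $p$. See \cite{Wang} for non-generic versions of their ghost theorem. In those cases the slopes are computed by the ghost series of Bergdall--Pollack \cite{BP}. No such formula is available in the locally irreducible case.

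We also compare the characteristic series of $U_p$ with a ghost series. From \cite{LTXZ1,LTXZ2} we take the use of abstract free modules, the corank estimate, ghost duality, and the idea of expanding at the ghost zeros. From \cite{LWX} we take the estimate in the Mahler basis, and the use of Atkin--Lehner theory to locate points of the Newton polygon. The new point is to exploit the multiple points of the spectral curve at the $p$-new forms. They give a maximum principle, and an induction in which each step replaces a scale by its logarithm and loses a factor $3$.

Sections \ref{model} and \ref{ghost} introduce the two series. We bound the ratios of their coefficients from above in Section \ref{poles}, and from below in Sections \ref{nonvan} and \ref{reson}. The theorem is deduced in Section \ref{const}.

\subsection*{Notation}
We normalize $v(p)=1$, and write $\lg y=\log(y+2)$ and $y^+=\max(y,0)$. Implied constants and the letter $C$, whose value may change, depend only on $p,N$. The valuation of a function on the unit disc or circle is its Gauss valuation. For $f=\sum f_nt^n$ put $w_h(f)=\min_n(v(f_n)-nh)$, and call $n$ \textit{dominant} if it attains the minimum. We often use the following fact on Newton polygons.
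\begin{equation}\label{span}
\parbox{0.85\textwidth}{If $f\neq0$ is analytic on $\mathbb G_m$, the difference of its extreme dominant indices is the number of its zeros with $v(t)=-h$.}
\end{equation}

\section{A free model}\label{model}

Let $\Gamma=\Gamma(N)$ and $\Gamma_0=\Gamma\cap\Gamma_0(p)$. The matrix $\Pi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$ normalizes $\Gamma_0$ and acts as an involution on $\Delta=\mathrm{Div}^0\mathbb P^1(\Q)$.

\begin{lem}
There is a surjection $P\to\Delta$ from a free $\Z[\Gamma]$-module of finite rank, and a $\Gamma_0$-semilinear involution $\Pi$ of $P$ lifting that of $\Delta$, which permutes some $\Z[\Gamma_0]$-basis without fixed points.
\end{lem}

\begin{proof}
By Manin's continued fraction argument there is a surjection $\pi:P_0\to\Delta$ with $P_0$ free of finite rank. If we twist the action of $\Gamma_0$ on $P_0$ by $\Pi$, then $\Pi\circ\pi$ is a second $\Gamma_0$-linear surjection from a free module of the same rank. By the proof of Schanuel's lemma, the two become isomorphic after adding a free summand of that rank which maps to zero. So $P_1=P_0^2$, mapped to $\Delta$ by $(\pi,0)$, has a semilinear automorphism $\varphi$ lifting $\Pi$. Take $P=P_1^2$ with the sum map and $\Pi(u,u')=(\varphi u',\varphi^{-1}u)$. A basis of the first summand and its image form the required basis.
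\end{proof}

Let $\rho$ be the rank of $P$ over $\Z[\Gamma]$, and $r=(p+1)\rho$. Fix a class $\nu$ modulo $p-1$ and put
\[\cZ=\{x\geq1:\ x\equiv\nu\bmod p-1\}.\]
Here $x$ stands for the weight $k=x+1$. Write $[u]_z=\omega(u)^{\nu-1}\langle u\rangle^{z-1}$ for $u\in\Z_p^\times$, where $\omega$ is the Teichm\"uller character. Matrices $\delta=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $p\mid c$ and $p\nmid d$ act on $\mathcal A=\Q_p\langle z,y\rangle$ by $(f|\delta)(y)=[cy+d]_zf(\delta y)$. On $\Hom_{\Gamma_0}(P,\mathcal A)$ define
\[(U\xi)(u)=\sum_{\gamma\in\Gamma_0\backslash(\Gamma-\Gamma_0)}\xi(\gamma\Pi u)|\gamma\Pi.\]
The basis of the lemma identifies this space with $\mathcal A^r$. This has a monomial basis over $\Q_p\langle z\rangle$, with $r$ elements of each degree in $y$. For a set $I$ of $n$ basis elements, let $U_I$ be the principal submatrix of $U$. Let $d(I)\geq0$ be the total degree of $I$ minus its least possible value. Put
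\[\theta(n)=\sum_{0\leq i<n}\big(\lfloor i/r\rfloor-\lfloor i/pr\rfloor\big)=\frac{(p-1)n^2}{2pr}+O(1).\]

\begin{prop}\label{hodge}
The operator $U$ is compact. Write $F(z,t)=\det(1-tU)=\sum c_n(z)t^n$. Then $v(c_n)\geq\theta(n)$, and $v(\det U_I)\geq\theta(n)+0.7\,d(I)-C\lg^2n$.
\end{prop}

\begin{proof}
The blocks of $U$ are $\Z$-linear combinations of operators $|\delta$ with $p\mid a$. For these, \cite[Proposition 3.14]{LWX} shows that the coefficient of $\binom yi$ in $\binom yj|\delta$ has valuation at least $i-\lfloor j/p\rfloor$. In the basis $j!\binom yj$, the $(i,j)$ entry therefore has valuation at least
\[\big(i-v(i!)\big)+v(\lfloor j/p\rfloor!).\]
This basis differs from the monomial one by an integral unitriangular matrix. Compactness follows, and the principal minors in the Mahler basis give $v(c_n)\geq\theta(n)$.

By Cauchy--Binet, $\det U_I$ is an integral combination of minors in the basis $j!\binom yj$, with row sets $I'$ such that $d'=d(I')\geq d(I)$. The column function above is nondecreasing. The row function is $\frac{p-2}{p-1}i$ plus a nonnegative term $O(\lg i)$. Finally, $I'$ differs from a set of least degree in $O(1+\sqrt{d'})$ elements. So these minors have valuation at least $\theta(n)+\frac34d'-C(1+\sqrt{d'})\lg n$, which suffices.
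\end{proof}

For an integer $z=M\geq1$, let $S_M$ be the $U$-stable subspace spanned by the $rM$ monomials of degree less than $M$. Put $d_x=(p-1)\rho x/2$.

\begin{prop}\label{classical}
Let $x\in\cZ$ and $M\geq1$.
\begin{enumerate}
\item There is $e=e(p,N)$ such that every eigenvalue of $U_p^e$ on $S_{x+1}(\Gamma_0(Np),\chi)$ is an eigenvalue of $U^e$ on $S_x$.
\item On $S_x$, the operator $U+\Pi$ has rank at most $\rho x$. Up to scalars, $\Pi$ permutes the monomials by an involution $\iota$ which takes degree $j$ to degree $x-1-j$.
\item $F$ vanishes to order at least $d_x$ at both points $(x,\pm p^{-(x-1)/2})$.
\item Let $b\equiv\nu-M\bmod p-1$, with $1\leq b\leq p-1$. For some $n\in[rM,rM+r]$,
\[v(c_n(M))=\rho M(p-b)+rM(M-1)/2+(n-rM)M.\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Modular symbols embed the cusp forms in $S_x\otimes\overline\Q_p$, through $P\to\Delta$. The double coset of $\mathrm{diag}(p,1)$ acts on them as the adjoint of $U_p$. On forms for $\Gamma_1(N)\cap\Gamma_0(p)$ this has the same eigenvalues as $U_p$, by the Fricke involution. Take $e$ even with $p^{e/2}\equiv1\bmod N$. Then the $e$-th power of this double coset and $U^e$ are the same sum. It runs over the $\Gamma_0$-cosets of integral matrices of determinant $p^e$ which are $\equiv1\bmod N$ and lie in the Iwahori double coset of $\mathrm{diag}(p^e,1)$.

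(2) On $S_x$ we have $U=\Pi\circ(\Tr-1)$. Here $\Tr$ is the trace to the $\Gamma$-equivariant maps, which form a space of dimension $\rho x$. Moreover $y^j|\Pi=(py)^{x-1-j}$.

(3) Both eigenspaces of $\Pi$, with eigenvalues $\pm p^{(x-1)/2}$, have dimension $rx/2$. Each meets $\ker\Tr$ in dimension at least $rx/2-\rho x=d_x$. So $1-tU$ has corank at least $d_x$ at both points.

(4) Use the coordinates $\xi(\gamma u)|\gamma$ on $S_M$, where $\gamma\in\Gamma_0\backslash\Gamma$ acts algebraically and $u$ runs over a $\Z[\Gamma]$-basis. Then $U$ is $\Pi$ composed with $\rho M$ copies of the matrix
\[J=\big(\omega^b(cd'-dc')\big)_{(c:d),(c':d')\in\mathbb P^1(\mathbb F_p)},\qquad\omega^b(0)=0.\]
If $b<p-1$, then $J\bar J^{\,t}=p$. If $b=p-1$, then $J+1$ is the all-ones matrix. In both cases $pJ^{-1}$ is integral. As $J$ has rank $b+1$ modulo $p$, we get $v(\det J)=p-b$. Hence the slopes on $S_M$ are at most $M$, and their sum is $\rho M(p-b)+rM(M-1)/2$. At $z=M$ the rows of $U$ of degree $j$ are divisible by $p^j$. So the slopes on the quotient by $S_M$ are at least $M$, and at most $r$ of them equal $M$. Take for $n$ the number of slopes $\leq M$.
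\end{proof}

\section{The ghost series}\label{ghost}

\begin{defn}
The \textit{ends} of $x\in\cZ$ are $\rho x$ and $p\rho x$, and its \textit{centre} is $rx/2$. Put
\[\ell(n,x)=|n-rx/2|,\qquad m_n(x)=(d_x-\ell(n,x))^+,\qquad g_n=\prod_{x\in\cZ}\big(p(z-x)\big)^{m_n(x)}.\]
Let $D_n=g_{n+1}/g_n$ and $\tau_n=c_n/g_n$. Let $A_x(l)$ be the maximum of $0$ and the numbers $v(x-x')$, where $x'\neq x$ has an end within distance $l$ of the centre of $x$.
\end{defn}

Comparing $\sum_xm_n(x)$ with the area of a triangle gives $v(g_n)=\theta(n)+O(1)$. Thus $v(\tau_n)\geq-C$. We also have
\begin{equation}\label{kinks}
D_n/D_{n-1}=\prod_{n\text{ an end of }x}p(z-x)\ \cdot\prod_{n\text{ the centre of }x}\big(p(z-x)\big)^{-2}.
\end{equation}

\begin{lem}\label{growth}
Let $z\in\Z_p$, $R\geq0$ and $n\leq n'$. If each $v(z-x)$ is replaced by $\min(v(z-x),R)$, then the valuation of $D_{n'}/D_n$ at $z$ becomes
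\[(n'-n)\big(1/r+O(p^{-R})\big)+O(R+1).\]
This remains true if we omit the factors $z-x$ for boundedly many $x$.
\end{lem}

\begin{proof}
Over $u$ consecutive elements of $\cZ$, the sum of $1+\min(v(z-x),R)$ is $u(\frac p{p-1}+O(p^{-R}))+O(R+1)$. Now use \eqref{kinks} and $\frac p{(p-1)^2}\big(\frac1\rho+\frac1{p\rho}-\frac4r\big)=\frac1r$.
\end{proof}

When $x\in\cZ$ is fixed, a hat means that all factors $z-x$ are omitted. With $n_0=rx/2$ and $l\geq0$, put
\[\sigma_+(l)=v(\hat D_{n_0+l}(x))-\tfrac{x-1}2,\qquad\sigma_-(l)=\tfrac{x-1}2-v(\hat D_{n_0-1-l}(x)),\]
the latter for $l<n_0$. The equality in the next lemma is the ghost duality of \cite{LTXZ1} for our series.

\begin{lem}\label{dual}
For $l<d_x$ we have $\sigma_+(l)=\sigma_-(l)=:\sigma(l)$, and $\sigma(l)=l/r+O(A_x(l)+\lg l)$. For all $l$ we have $\sigma_\pm(l)\geq l/r+A_x(l)-C\lg l$.
\end{lem}

\begin{proof}
Let $\rho x\leq n<p\rho x$ and $j=\lfloor n/\rho\rfloor$. Put $\alpha=\lfloor\frac{j-x}{p-1}\rfloor$ and $\beta=\lfloor\frac{px-1-j}{p-1}\rfloor$, so that $\alpha+\beta=x-1$. Let $s(y)$ be the sum of $1+v(x-x')$ over $x'\in\cZ-\{x\}$ with $x'\leq y$. Then
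\[v(\hat D_n(x))=\pm1+\big(s(j)-s(x)\big)-\big(s(x)-s(j/p)\big)-2\big(s(\tfrac{2j}{p+1})-s(x)\big).\]
The first bracket is $\alpha+v(\alpha!)$ and the second is $v(\beta!)$. The reflection $n\mapsto2n_0-1-n$ exchanges $\alpha$ and $\beta$, and it negates the other two terms. This proves the equality.

Hence $2\sigma(l)$ is the valuation at $x$ of $\hat D_{n_0+l}/\hat D_{n_0-1-l}$, and Lemma \ref{growth} applies. The centres involved have $v(x-x')\leq C\lg l$. The ends with $v(x-x')\geq1$ occur in pairs $p\rho x'$, $\rho x''$ symmetric about $n_0$, where $x''-x=-p(x'-x)$. So truncation at $R=C\lg l$ lowers the valuation by at least $2A_x(l)-1-2R$. This gives both estimates for $l<d_x$. For $l\geq d_x$ all weights involved are $O(l)$. Then all $v(x-x')$ are $O(\lg l)$, and Lemma \ref{growth} compares $\sigma_\pm(l)$ with $\sigma(0)$.
\end{proof}

\begin{lem}\label{touch}
Let $M\geq1$ and $R\geq0$. Suppose $v(M-x)\leq R$ for all $x\in\cZ$ with $|x-2M|\leq2$. Then $v(\tau_n(M))\leq C(R+1)$ for some $n\in[rM,rM+r]$.
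\end{lem}

\begin{proof}
Take $b$ as in Proposition \ref{classical}(4), and let $y=x-M$ run over the positive integers $\equiv b\bmod p-1$. Put $K(X)=\sum_y(X-y)^+(1+v(y))$ and $K_0(X)=\sum_y(X-y)^+$. Then $K(X)=K_0(X)+pK(X/p)$. Hence
\begin{align*}
v(g_{rM}(M))/\rho&=K(pM)-(p+1)K(M)+pK(M/p)\\
&=K_0(pM)-K_0(M)=M(p-b)+(p+1)M(M-1)/2.
\end{align*}
With right derivatives, we get in the same way
\[v(D_{rM}(M))=K'(pM)-2K'(M)+K'(M/p)=K_0'(pM)-K_0'(M)=M.\]
By \eqref{kinks}, $v(D_n(M))\geq M-C(R+1)$ for $rM\leq n\leq rM+r$. Now apply Proposition \ref{classical}(4).
\end{proof}

\section{A maximum principle}\label{poles}

Write the Laurent expansion of $\tau_n$ at $x$ as $\sum_ea_{n,e}(x)(z-x)^e$, and let $\pi_{n,x}$ be its polar part. By Weierstrass division,
\[\tau_n=H_n+\sum_{x\in\cZ}\pi_{n,x},\qquad H_n\in\Q_p\langle z\rangle,\quad v(H_n)\geq-C.\]

\begin{thm}\label{uniform}
There is $c>0$ such that for all $n$, $x$ and $s\geq1$, with $\ell=\ell(n,x)$,
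\[v(a_{n,-s}(x))\geq sA_x(\ell)+cs(\ell+s)-C.\]
\end{thm}

The constants do not depend on $n$. The following consequences are immediate.

\begin{cor}\label{polar}
Let $z\neq x$ and $z'$ lie in $\mathcal O_{\bC_p}$. Put $\mu=v(z-x)$ and $\ell=\ell(n,x)$.
\begin{enumerate}
\item If $\mu\leq A_x(\ell)+c\ell/2$, then $v(\pi_{n,x}(z))\geq c\ell/2-C$.
\item We have $v(\pi_{n,x}(z))\geq-C(\mu+1)^2$. If $v(z'-z)>\mu$, then
\[v(\pi_{n,x}(z')-\pi_{n,x}(z))\geq v(z'-z)-C(\mu+1)^2.\]
\end{enumerate}
\end{cor}

The proof of the theorem needs three lemmas. The first is a non-uniform version of it.

\begin{lem}\label{apriori}
For some $c>0$ we have $v(a_{n,-s}(x))\geq cs(\ell(n,x)+s)-C\lg^2n$.
\end{lem}

\begin{proof}
It is enough to treat $\det U_I/g_n$ for $|I|=n$. Put $d=d(I)$. A \textit{particle} is an element of $I$ of degree $\geq n/r-1$, and a \textit{hole} is a monomial outside $I$ of degree $\leq n/r$. There are $O(1+\sqrt d)$ of these. The distances of their degrees from $n/r$ add up to at most $d+O(1+\sqrt d)$.

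At $z=x$ the matrix $U_I$ is block triangular. By Proposition \ref{classical}(2), its corank is at least
\[\#\{i\in I:\ \deg i<x,\ \iota(i)\notin I\}-\rho x.\]
If $n\leq rx/2$, this cardinality is at least $n-\delta(x)$, where $\delta(x)$ is twice the number of particles of degree $\geq(x-1)/2$. If $n>rx/2$, it is at least $rx-n-\delta(x)$, where $\delta(x)$ is twice the number of holes of degree $\leq(x-1)/2$. Hence
\[\det U_I/g_n=H\cdot\prod_x(z-x)^{-\delta(x)},\qquad H\in\Q_p\langle z\rangle,\quad v(H)\geq0.7\,d-C\lg^2n.\]
A particle or hole at distance $u$ adds $2$ to $\delta$ on an interval of length $2u+O(1)$ with an endpoint at $2n/r$. So if $\delta(x)>0$, all other poles have $v(x-x')\leq C\lg d$, and
\[\sum_{x'\neq x}\delta(x')v(x-x')\leq\frac{4d}{(p-1)^2}+C(1+\sqrt d)\lg d.\]
Since $p\geq5$, the polar coefficients at $x$ have valuation at least $0.4\,d-C\lg^2n$. Finally, $\delta(x)\geq s$ requires $s/2$ particles or holes at distance at least $\ell(n,x)/r-1$. At most $r$ of them have the same degree, so $s(\ell(n,x)+s)\leq C(d+1)$.
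\end{proof}

We fix such a $c$, with $c<1/(16r)$.

\begin{lem}\label{regular}
Let $f$ be meromorphic on the closed unit disc with poles in $\cZ$, and let $v(f)\geq-B$. Suppose that for all $x'$ and $s\geq1$ its coefficient of $(z-x')^{-s}$ has valuation at least $cs(\ell(n,x')+s)-B$. Then for $e\geq0$ its coefficient of $(z-x)^e$ has valuation at least $-B-C(e+1)\lg^2(\ell(n,x)+e)$.
\end{lem}

\begin{proof}
Put $\ell=\ell(n,x)$ and $\ell'=\ell(n,x')$. For $x'\neq x$ we have $v(x-x')\leq C\lg(\ell+\ell')$. So the term of order $-s$ at $x'$ contributes at least $cs(\ell'+s)-B-C(s+e)\lg(\ell+\ell')$. Minimize over $s$ and $\ell'$.
\end{proof}

We now use the multiple points of $F$. Fix $x$ and $n\leq rx/2$ with $\ell=\ell(n,x)<d_x$. Put $\eps=z-x$, and let $D$ be $\hat D_{n-1}$ or $\hat D_n$. Substitute $t=Tp^{-(x-1)/2}D(x)/D(z)$ and write
\begin{equation}\label{Psi}
\Psi(\eps,T)=\frac{F(z,t)}{g_nt^n}=\sum_k\tau_{n+k}\,\vartheta_k\,\eps^{m_{n+k}(x)-m_n(x)}T^k=\sum_i\eps^i\Psi_i(T),
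\end{equation}
where
\[\vartheta_k=\frac{\hat g_{n+k}}{\hat g_nD^k}\big(p^{-(x-1)/2}D(x)\big)^k.\]
Each $\Psi_i$ is analytic on $\mathbb G_m$. By Proposition \ref{classical}(3),
\begin{equation}\label{divis}
(1-T^2)^{\ell-i}\text{ divides }\Psi_i\qquad(i<\ell).
\end{equation}
For $n\geq rx/2$ we reflect all indices in the centre and replace $T$ by $T^{-1}$. The arguments below are symmetric under this reflection, so we only write out the first case.

\begin{lem}\label{local}
If $s\geq1$ and $a_{n,-s}(x)\neq0$, there are $n'$ and $e$, with $\ell'=\ell(n',x)\geq\ell+s$ and $0\leq e\leq\ell'-\ell$, such that
\[v(a_{n,-s}(x))\geq sA_x(\ell)+v(a_{n',e}(x))+(\ell'^2-\ell^2)/4r-C.\]
\end{lem}

\begin{proof}
Take $D=\hat D_{n-1}$ and put $A=A_x(\ell)$. The constant term of $\Psi_{-s}$ is $a_{n,-s}(x)$. By \eqref{span} and \eqref{divis}, $\Psi_{-s}$ has a dominant index $k=-u$ or $k=2\ell+u$ on the unit circle, with $u\geq s$. Put $n'=n+k$, so $\ell'=\ell+u$.

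Let $R=A+C\lg\ell'$. Then $\vartheta_k$ is analytic on the disc $v(\eps)\geq R$. By Lemma \ref{dual}, on this disc $\vartheta_{2\ell}$ has Gauss valuation $0$ and $\hat D_{n+2\ell}/D$ has Gauss valuation $2\sigma(\ell)$. Apply Lemma \ref{growth}, truncated at $C\lg\ell'$, to each of the $u$ steps outside $[0,2\ell]$. It shows that the Gauss valuation of $\vartheta_k$ is at least
\[u\sigma(\ell)+u^2/2r-Cu\lg\ell'\ \geq\ uA+(\ell'^2-\ell^2)/2r-Cu\lg\ell'.\]
We have $m_{n'}(x)-m_n(x)\geq-u$. So the coefficient of $T^k$ in $\Psi_{-s}$ is a sum of products of some $a_{n',e}(x)$ with a Taylor coefficient of $\vartheta_k$ of order at most $u-s-e$. Hence for some $e\leq u-s$,
\[v(a_{n,-s}(x))-sA\ \geq\ v(a_{n',e}(x))+eA+(\ell'^2-\ell^2)/2r-C(u+|e|)\lg\ell'.\]
If $e\geq0$, we stop. Otherwise $eA\geq eA_x(\ell')$, and we repeat the argument with $(n',-e)$. This terminates, since poles require $\ell'<d_x$. Let $\ell=\ell_0<\ell_1<\cdots$ be the resulting distances. Each $|e|$ is bounded by the current or the next value of $u$. So the errors add up to at most
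\[C\sum_i(\ell_i-\ell_{i-1})\lg\ell_i\leq\sum_i(\ell_i^2-\ell_{i-1}^2)/4r+C.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Lemma \ref{local} gains nothing when $s(\ell+s)$ is small, so we first remove those poles. Let $L$ be large; the constants below do not depend on it. Let $j(\ell)\leq\sqrt L$ be the largest $s\geq0$ with $s(\ell+s)\leq L$. Put
\[Q_n=\prod_{x\in\nu+(p-1)\Z}(z-x)^{j(\ell(n,x))},\qquad f_n=Q_n\tau_n.\]
For each $1\leq s\leq\sqrt L$, the $x'$ with $j(\ell(n,x'))\geq s$ form a run whose length is independent of $n$, up to $O(1)$. Hence there is $V=V(L)$ such that
\[v(\hat Q_n(x))=V+O\big(\sqrt L\lg(\ell(n,x)+L)\big).\]
Every zero $x'$ of $\hat Q_n$ has $v(x-x')\leq C\lg(\ell(n,x)+L)$.

We have $v(f_n)\geq-C_0$ for a constant $C_0$. Let $B_n$ be the least $B\geq C_0$ for which $f_n$ satisfies the hypothesis of Lemma \ref{regular}. Apply that lemma and divide by $Q_{n'}$. With $\ell'=\ell(n',x)$ we get
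\begin{equation}\label{reg}
v(a_{n',e}(x))\geq-B_{n'}-V-C(e+\sqrt L)\lg^2(\ell'+L)\qquad(0\leq e\leq\ell').
\end{equation}

By Lemma \ref{apriori}, $B_n=O(\lg^2n)$. So for $0<\eta\leq1/(32r)$ we may choose $n$ maximizing $B_n-\eta n$. We claim that $B_n=C_0$.

Fix $x$ and $s>j(\ell)$, where $\ell=\ell(n,x)$. Take $n',e$ from Lemma \ref{local}, and put $X=(\ell'-\ell)\ell'$. Then $X\geq s(\ell+s)>L$ and $e\leq\sqrt X$. So the last term of \eqref{reg} is $O(\sqrt X\lg^2X)$, which is at most $X/16r$ if $L$ is large. Also $B_{n'}\leq B_n+2\eta\ell'\leq B_n+X/16r$. Therefore
\[v(a_{n,-s}(x))\geq s(\ell+s)/8r-V-B_n\qquad(s>j(\ell)).\]
The Taylor coefficient of $\hat Q_n$ of order $i$ has valuation at least $V-C(i+\sqrt L)\lg(\ell+L)$. It contributes to the coefficient of $(z-x)^{-s'}$ in $f_n$ through $s=s'+j(\ell)+i$. Absorbing the error as before, we find that this coefficient has valuation at least $s'(\ell+s')/16r-B_n$. Since $c<1/(16r)$, none of the finitely many polar conditions defining $B_n$ is an equality. This proves the claim.

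Thus $B_{n'}\leq C_0+\eta n'$ for all $n'$. Let $\eta\to0$, keeping $L$ fixed. Then \eqref{reg} and Lemma \ref{local} give the theorem.
\end{proof}

\section{Nonvanishing}\label{nonvan}

For $\cS\subseteq\cZ$ put $\tau_n^{\cS}=H_n+\sum_{x\in\cS}\pi_{n,x}$. Let $\kappa=c/80$.

\begin{prop}\label{unit}
There are constants $\Lambda_0,C_1$ with the following property. Let $z\in\Z_p$, and let $\cS\subseteq\cZ-\{z\}$ contain every $x\in\cZ$ with $v(z-x)\leq\Lambda_0$. Let $J$ consist of $\Lambda\geq\Lambda_0$ consecutive positive integers. Suppose that
\[v(z-x)\leq A_x(\ell(n,x))+\kappa(\ell(n,x)+2\Lambda)\qquad(x\in\cS,\ n\in J).\]
Then $v(\tau_n^{\cS}(z))\leq C_1$ for some $n\in J$.
\end{prop}

\begin{proof}
We approximate $z$ by an integer $M$ and use Lemma \ref{touch}. Fix a large integer $q$, and then $\Lambda_0$ large in terms of $q$. Call $x$ \textit{near} $M$ if $|x-2M|\leq q^2$, and \textit{far} otherwise.

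At most one integer $k_0$ with $|k_0|\leq q^2$ has $v(z+k_0)>\log_p(2q^2)$. As $p\geq5$, there is a class of $M$ modulo $p-1$ for which $2M+k_0\not\equiv\nu$. Consider the $M$ in this class with $M\equiv z\bmod p^q$ and $[rM,rM+r]\subseteq J$. For these, every near $x\in\cZ$ satisfies $v(z-x)=v(M-x)\leq C\lg q$. In particular it lies in $\cS$.

Let $n\in[rM,rM+r]$, and let $x$ be far with $m_n(x)>0$. Then $x'=px-(p-1)M$ lies in $\cZ-\{x\}$. Its end $\rho x'$ is at distance $\frac{p-1}{p+1}\ell(rM,x)\leq\ell(n,x)$ from the centre of $x$. So $A_x(\ell(n,x))\geq v(x'-x)=v(M-x)$, and Corollary \ref{polar}(1) applies at $M$.

We choose $M$ so that it also applies at $z$, for all far $x\in\cS$ and all such $n$. If it fails, then $v(z-x)>c\ell(n,x)/2$, and the hypothesis gives $\ell(n,x)<\Lambda/10$. Among the $x$ whose centre is this close to $J$, at most one has $v(z-x)>\log_p(C\Lambda)$. It excludes at most a third of our $M$. For each integer $w$ with $q^2/C\leq w\leq\log_p(C\Lambda)$, there are $O(\Lambda p^{-w})$ such $x$ with $v(z-x)=w$, and each excludes $O(w)$ values of $M$. We have at least $\Lambda/(Cp^q)$ values available, so one survives.

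For this $M$, Corollary \ref{polar} gives $v(\tau_n^{\cS}(z)-\tau_n(M))\geq q-C\lg^2q$. By Lemma \ref{touch}, $v(\tau_n(M))\leq C\lg q$ for one of these $n$. The result follows.
\end{proof}

\section{Resonances}\label{reson}

At $z\in\cZ$, the ghost slopes have a large gap at each end of $z$. Every step that we take away from the end will cost the size of this gap. So we need a coefficient $\tau_n(z)$ which is not too small, with $n$ very close to the end. Fix an integer $L_0>\Lambda_0/\kappa$ with $L_0^2\geq C_1$.

\begin{defn}
Let $n$ be an end of $z\in\cZ$. We call $\ell(n,x)$ the \textit{distance} of $x$. An element $x\in\cZ-\{z\}$ is \textit{resonant} for $(z,n)$ if $\ell(n,x)>L_0$ and $v(z-x)\geq\kappa\ell(n,x)$. For $L_0\leq L\leq\infty$, write $\tau^L=\tau^{\cS}$, where $\cS$ omits $z$ and the resonant $x$ of distance $>L$. The \textit{scale} of $(z,n,L)$ is the largest distance $\leq L$ of a resonant $x$, or $L_0$ if there is none.
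\end{defn}

Suppose that $x\neq x'$ have distances $\ell\leq\ell'$, and that $v(z-x),v(z-x')\geq\kappa\ell-1$. Then $p^{\kappa\ell-1}\leq|x-x'|\leq C\ell'$, so
\begin{equation}\label{sparse}
\ell\leq C\lg\ell'.
\end{equation}
Similarly, $|x-z|\leq C(z+\ell)$ shows that every scale is $O(\lg z)$.

\begin{thm}\label{end}
Let $(z,n,L)$ have scale $\lambda$. For each choice of sign there is $0\leq k\leq C\cdot3^{\log^*\lambda}$ such that $v(\tau^L_{n\pm k}(z))\leq\lambda^2$.
\end{thm}

\begin{proof}
Let $E(\lambda)$ be the least bound for $k$ that works for all triples of scale at most $\lambda$. We first check that $E(\lambda)\leq6\lambda$. For a triple of scale $\lambda$, apply Proposition \ref{unit} to $J=n\pm(3\lambda,6\lambda]$. An $x\in\cS$ of distance $>\lambda$ satisfies its hypothesis because it is not resonant. An $x$ of distance $\leq\lambda$ satisfies it because $n$ is an end of $z$, so that $A_x(\ell(n',x))\geq v(z-x)$ for $n'\in J$. If $J$ contains a nonpositive integer, use $\tau_0=1$ instead.

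Iterating $\ell\mapsto C\lg\ell$ reaches a constant in $\log^*\ell+O(1)$ steps. So it suffices to prove that
\[E(\ell)\leq3E(C\lg\ell)\]
for large $\ell$. Let $x$ be resonant of large distance $\ell$. By \eqref{sparse} it is the only one with this distance, and we may take $L=\ell$. Put $\mu=v(z-x)\geq\kappa\ell$ and $E=E(C\lg\ell)\leq C\lg\ell$. From $p^\mu\leq|z-x|\leq C(x+\ell)$ we get $d_x>\ell$.

By symmetry, assume $n<rx/2$. As in Lemma \ref{dual}, the mirror image $n^*=n+2\ell$ is an end of some $z^*\in\cZ$ with $v(z^*-x)=\mu\pm1$. Any other end within distance $\ell$ of $[n,n^*]$ belongs to an $x'$ which differs from $z$ or $z^*$ by a nonzero $O(\ell)$. Hence $v(x'-x)\leq C\lg\ell$ for it. In particular
\[\sigma:=\sigma(\ell-1)=\ell/r+O(\lg\ell).\]

\textit{Step 1: the constant terms at $x$.} For $0\leq k\leq E$ we claim that
\begin{equation}\label{cong}
v\big(\tau^{\ell-1}_{n\pm k}(z)-a_{n\pm k,0}(x)\big)\geq\kappa\ell/2.
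\end{equation}
A pole $x'\neq x$ of distance $\leq\ell^2$ has $v(z-x')=v(x-x')\leq C\lg\ell$. It occurs in both terms, and Corollary \ref{polar}(2) applies. Poles of larger distance are negligible by Corollary \ref{polar}(1): at $x$ always, and at $z$ when they are not resonant. This proves \eqref{cong}.

Next, $A_x(\ell)\geq\max(\mu,v(z^*-x))$. So Corollary \ref{polar}(1) shows that $\pi_{n-k,x}(z)$ and $\pi_{n^*+k,x}(z^*)$ have valuation at least $\kappa\ell/2$. In particular the analogue of \eqref{cong} holds for $(z^*,n^*)$ and the indices $n^*+k$, whether or not $x$ is resonant for this pair.

By \eqref{sparse}, both $(z,n,\ell-1)$ and $(z^*,n^*,\ell-1)$ have scale at most $C\lg\ell$. Since $\tau^\ell_{n-k}=\tau^{\ell-1}_{n-k}+\pi_{n-k,x}$, the sign $-$ is settled. We also obtain $0\leq k_1,k_2\leq E$ with
\begin{equation}\label{k12}
v(a_{n+k_1,0}(x))\leq C\lg^2\ell,\qquad v(a_{n^*+k_2,0}(x))\leq C\lg^2\ell.
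\end{equation}

\textit{Step 2: moving $z$.} Choose $\zeta\in\bC_p$ with $v(\zeta-z)=\mu^3+\frac12$. Then $v(\zeta-x')\leq\mu^3+\frac12$ for all $x'\in\cZ$. It follows that
\begin{equation}\label{zeta}
v(\zeta-x')\leq C\lg^3|x'-x|\qquad(x'\neq x).
\end{equation}
So the argument for \eqref{cong} gives $v(\tau_{n^*+k_2}(\zeta))\leq C\lg^2\ell$.

Every $x'$ with $v(z-x')>\mu$ has distance at least $p^\mu/C$. So does every resonant $x'$ of distance $>\ell$, and then $v(z-x')>\mu$. Apply Corollary \ref{polar}(2) to the poles with $v(z-x')\leq\mu$, and Corollary \ref{polar}(1) to the others. This gives $v(\tau_{n+k}(\zeta)-\tau^\ell_{n+k}(z))>\ell^2$ for $0\leq k\leq\ell$. It remains to find $0\leq k\leq3E$ with $v(\tau_{n+k}(\zeta))\leq\ell^2$.

\textit{Step 3: the extreme coefficients.} Form \eqref{Psi} with $D=\hat D_n$. Put $\eps_0=\zeta-x$ and $G=\mu-\sigma$, and write $\Psi(\eps_0,T)=\sum\psi_kT^k$.

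For $0\leq k\leq2\ell$ put $k'=\min(k,2\ell-k)$. Then $\vartheta_k$ has no zero or pole with $v(\eps)\geq C\lg\ell$. By Lemmas \ref{growth} and \ref{dual},
\begin{equation}\label{inside}
v(\vartheta_k(0)\eps_0^{k'})=k'G+k'^2/2r+O(k'\lg\ell).
\end{equation}
For $k=-u$ or $k=2\ell+u$ with $u\geq1$, we have $\vartheta_k=(\eps-\delta)^u\vartheta'_k$, where $\delta=z-x$ or $z^*-x$ respectively. The function $\vartheta_k'$ is analytic on $v(\eps)\geq C\lg(\ell+u)$, and its Gauss valuation there is
\begin{equation}\label{outside}
u\sigma+u^2/2r+O(u\lg(\ell+u)).
\end{equation}
For these $k$, Theorem \ref{uniform} and \eqref{zeta} give $v(\tau_{n+k}(\zeta))\geq-C\lg^6(\ell+u)$; the pole at $x$ is harmless because $A_x(\ell)\geq\mu$. Using Lemma \ref{growth} and \eqref{zeta} to evaluate $\vartheta_k$ at $\eps_0$, we get
\begin{equation}\label{tail}
v(\psi_k)\geq u\sigma+u^2/4r-Cu\lg^6(\ell+u),
\end{equation}
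with an additional term $u(\mu^3-\mu)$ if $k<0$. On the other hand, $v(\psi_{2\ell+k_2})\leq k_2\sigma+C\lg^2\ell$. Therefore, on the unit circle,
\begin{equation}\label{dom}
v(\Psi(\eps_0,T))\leq C\ell\lg\ell,\text{ and all dominant indices lie in }[0,2\ell+E].
\end{equation}

\textit{Step 4: the expansion in $\eps$.} Let $\Psi_{i,k}$ be the coefficient of $T^k$ in $\Psi_i$. Bound the Laurent coefficients of $\tau_{n+k}$ by Theorem \ref{uniform} and Lemma \ref{regular}. For $0\leq k\leq2\ell$ and $i\geq k'$, \eqref{inside} gives
\begin{equation}\label{A}
v(\eps_0^i\Psi_{i,k})\geq iG+(i-k')\sigma-C(i+1)\lg^2(\ell+i).
\end{equation}
For the other $k$ and all $i$, \eqref{outside} gives
\begin{equation}\label{B}
v(\eps_0^i\Psi_{i,k})\geq i^+\mu+u\sigma+u^2/2r-C(i^++u)\lg^2(\ell+u+i^+).
\end{equation}
Indeed, $(1-\delta/\eps)^u$ contains only nonpositive powers of $\eps$, and its terms have valuation at least $-u$ at $\eps_0$. Each positive power of $\eps$ in the remaining factors gains $\mu$. Negative powers are paid for by the term $sA_x\geq s\mu$ of Theorem \ref{uniform}.

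For $i<0$, it follows from \eqref{span}, \eqref{divis} and \eqref{B} that
\begin{equation}\label{neg}
v(\eps_0^i\Psi_i)\geq\sigma/2.
\end{equation}
For $0\leq i<\ell$ put $f_i=\eps_0^i\Psi_{i,i}$. The series $\eps_0^i\Psi_i-f_iT^i(1-T^2)^{\ell-i}$ is divisible by $(1-T^2)^{\ell-i}$ and has no term $T^i$. Unless it is zero, it therefore has a dominant index outside $[i,2\ell-i]$. Hence
\begin{equation}\label{fold}
\eps_0^i\Psi_i=T^i(1-T^2)^{\ell-i}\big(f_i+e_i(T)\big),\qquad v(e_i)\geq iG+\sigma/2-Ci\lg^2\ell.
\end{equation}
By \eqref{A}, \eqref{k12} and \eqref{inside},
\begin{equation}\label{f}
v(f_i)\geq iG-C(i+1)\lg^2\ell,\qquad v(f_{k_1})\leq k_1G+C\lg^2\ell.
\end{equation}
In the second estimate the polar part of $\tau_{n+k_1}$ is negligible, by Theorem \ref{uniform}.

The Laurent series need not converge at $\eps_0$, so we must bound
\[\Theta=\Psi(\eps_0,T)-\sum_{i<\ell}\eps_0^i\Psi_i\]
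separately. Discard from \eqref{Psi} the terms with $|k|>\mu^2$, and the polar parts of distance $>\mu^5$. By \eqref{tail}, \eqref{B} and Theorem \ref{uniform}, this changes $\Theta$ by a series of valuation at least $\mu^3$. All remaining poles $x'\neq x$ have $v(x-x')\leq C\lg\mu$. So the Laurent series now converges at $\eps_0$, and \eqref{A} and \eqref{B} hold with their logarithms capped at $C\lg\mu$. Summing over $i\geq\ell$, we find that
\begin{equation}\label{Theta}
v(\Theta)\geq\ell G-C\ell\lg^2\ell,
\end{equation}
and that the coefficients of $T^0,\dots,T^E$ in $\Theta$ have valuation at least $\ell\mu/2$.

\textit{Step 5: conclusion.} Put $H=\ell^{1/3}$. Suppose first that $G\leq H$. Choose $k\in[0,E]$ minimizing $v(f_k)+k(2H-G)$. Then $v(f_i)>v(f_k)$ for $0\leq i<k$, and $v(f_k)\leq kG+O(H\lg\ell)$ by \eqref{f}. By \eqref{fold}, the terms $f_i$ contribute to $\psi_k$ the sum of $f_k$ and an integral combination of the $f_i$ with $i<k$. All other contributions have valuation at least $kG+\ell/C$. This follows from \eqref{neg} and \eqref{fold} for $i\leq k$, from \eqref{A} for $k<i<\ell$, and from the last sentence of Step 4. So $v(\psi_k)=v(f_k)$, and \eqref{inside} gives $v(\tau_{n+k}(\zeta))\leq\ell^2$.

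Now suppose that $G>H$. Write
\[\sum_{i\leq E}\eps_0^i\Psi_i=(1-T^2)^{\ell-E}\,\Xi(T).\]
Choose a rational $H'\in[H/2,H]$ such that the finite numbers $v(f_i)-i(G-H')$, for $0\leq i\leq E$, are distinct. Evaluate $\Xi$ at a unit $T$ with $v(1-T^2)=G-H'$. By \eqref{neg}, \eqref{fold} and \eqref{f}, one of the terms $f_iT^i(1-T^2)^{E-i}$ dominates. Its valuation is at most
\[k_1G+C\lg^2\ell+(E-k_1)(G-H')\leq EG+C\lg^2\ell.\]
So the Gauss valuation of $\Xi$ is at most $EG+C\lg^2\ell$. The terms with $E<i<\ell$ and $\Theta$ have valuation at least $(E+1)G-C\lg^3\ell$, which is larger. Hence $\Psi(\eps_0,T)$ has at least $2(\ell-E)$ zeros on the unit circle. By \eqref{span} and \eqref{dom}, its smallest dominant index $k$ satisfies
\[0\leq k\leq2\ell+E-2(\ell-E)=3E,\]
and $v(\psi_k)\leq C\ell\lg\ell$. Again \eqref{inside} gives $v(\tau_{n+k}(\zeta))\leq\ell^2$.
\end{proof}

\section{Local constancy of slopes}\label{const}

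For $x\in\cZ$, let $E_x\geq1$ be the bound of Theorem \ref{end} for the two ends of $x$, with $L=\infty$. Thus $E_x\leq C\cdot3^{\log^*x}$.

Fix $z\in\Z_p$ and a large $h$, and put $Y=\lg h$. Choose $n_1=\lceil Ch\rceil$ so that $v(c_n),v(g_n)>n(h+1)$ for $n>n_1$. Let $x$ be an element of $\cZ\cap[1,2n_1]$ nearest to $z$, and put $\mu=v(z-x)\leq\infty$. All other elements $x'$ of this set have $v(z-x')\leq CY$. For $0\leq h'\leq h+1$ put
\[\Phi(h')=\min_n\big(v(g_n(z))-nh'\big)\leq0.\]

\begin{prop}\label{twosided}
There is a constant $C_2$ such that, for $0\leq h'\leq h+1$:
\begin{enumerate}
\item $w_{h'}(F(\zeta,t))\geq\Phi(h')-CY^2$ for all $\zeta\in\bC_p$ with $v(\zeta-z)\geq C_2h$;
\item $w_{h'}(F(z,t))\leq\Phi(h')+CE_x\min(\mu,h)+Y^C$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $y=(x-1)/2$, $m_n=m_n(x)$ and $W(n)=v(\hat g_n(x))-ny$. Write $c_n=\sum_ic_{n,i}(z-x)^i$. Take $R=CY$ so large that $\hat g_n$ has no zero on the disc $v(\cdot-x)\geq R$ for $n\leq h^2$. By Theorem \ref{uniform}, $\tau_n$ has valuation at least $-CY^2$ at the Gauss point of this disc. Hence
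\begin{equation}\label{T1}
v(c_{n,i})-ny\geq W(n)-(i-m_n)R-CY^2\qquad(n\leq h^2).
\end{equation}
For $i<d_x$ put $n_-=\rho x+i$ and $n_+=p\rho x-i$. By Lemma \ref{dual}, $W(n_-)=W(n_+)$. We claim that for all $n$,
\begin{equation}\label{T2}
v(c_{n,i})-ny\geq W(n_\pm)-CY^2.
\end{equation}
By Proposition \ref{classical}(3) and \eqref{span}, it suffices to check this for $n\notin(n_-,n_+)$. For $n>h^2$ it follows from Proposition \ref{hodge}. Otherwise, let $u$ be the distance from $n$ to the nearer of $n_\pm$. Then $i-m_n\leq u$, and $W(n)-W(n_\pm)\geq u^2/2r-CuY$ by Lemma \ref{dual}. So \eqref{T1} gives the claim.

(1) The terms with $n>n_1$ can be ignored. If $v(\zeta-x)<R$, use Corollary \ref{polar}(2). Otherwise use \eqref{T1} for $i\geq m_n$, and \eqref{T2} for $i<m_n$; in the latter case $n_-<n<n_+$. We obtain
\[w_{h'}(F(\zeta,t))\geq\min_n\big(v(g_n(\zeta))-nh'\big)-CY^2.\]
If $\mu<C_2h$, this minimum is $\Phi(h')$. Suppose $\mu\geq C_2h$. We have $v(\hat D_n(x))=O(h)$ between the ends of $x$. So for large $C_2$, no $n$ with $m_n>0$ attains the minimum, at $\zeta$ or at $z$. Again the minimum is $\Phi(h')$.

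(2) Both $w_{h'}(F(z,t))$ and $\Phi(h')$ are locally constant in $z$, so we may assume $z\neq x$. Let $n$ attain $\Phi(h')$. Then $h'\leq v(D_n(z))$, and $v(D_{n-1}(z))\leq h'$ if $n>0$. Call $v(g_{n'}(z))-n'h'-\Phi(h')$ the \textit{excess} of $n'$. We look for an $n'$ for which both the excess and $v(\tau_{n'}(z))$ are small.

Suppose $\mu\leq Y^{10}$. Then $v(D_j(z))=j/r+O(Y^{10})$ for $j\leq2n_1$. Apply Proposition \ref{unit} to $\cS=\{x':v(z-x')\leq Y^{10}\}$ and the $\lceil Y^{11}\rceil$ integers following $n$. We get $n'$ with $v(\tau_{n'}(z))\leq C_1$ and excess at most $Y^C$.

Suppose $\mu>Y^{10}$. For $j\leq h^2$, Lemma \ref{growth} gives
\[v(D_j(z))=j/r+O(Y)+(m_{j+1}-m_j)\mu.\]
In particular $n\neq rx/2$. We treat $n<rx/2$, and look for $n'$ on the left. For $n>rx/2$ one looks on the right in the same way. If $n\geq\rho x$, comparison with the index $rx-n$ shows that $h'\leq y$. If $n\leq Y^6$, it follows in all cases that $h'\leq Y^C$, and we take $n'=0$. For $n>Y^6$ there are three cases.

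\textit{(a) $|n-\rho x|\leq Y^5$.} Theorem \ref{end} gives $n'=\rho x-k$ with $k\leq E_x$ and $v(\tau_{n'}(x))\leq CY^2$; note that $\tau_{n'}$ has no pole at $x$. By Corollary \ref{polar}(2), the same bound holds at $z$. The excess of $\rho x$ is at most $Y^C$. Each further step to the left adds at most $C\min(\mu,h)+Y^C$.

\textit{(b) $n<\rho x-Y^5$.} Apply Proposition \ref{unit} to $\cS=\{x':v(z-x')\leq Y^2\}$ and $J=[n-2Y^4,n-Y^4]$. We get $n'$ with $v(\tau_{n'}^{\cS}(z))\leq C_1$ and excess at most $Y^C$. Here $\tau_{n'}^{\cS}=\tau_{n'}$.

\textit{(c) $n>\rho x+Y^5$.} Choose $n'$ as in (b). Now $\tau^{\cS}_{n'}=\tau_{n'}-\pi_{n',x}$, so $v(a_{n',0}(x))\leq C_1$ by Corollary \ref{polar}(2). From $v(D_{n-1}(z))\leq h'\leq y$ we get $\sigma(\ell(n,x))\geq\mu$. Hence $\ell(n',x)\geq Y^9$, and $\sigma(l)\geq\mu+Y^3$ for $\ell(n',x)\leq l<d_x$. Divide each term $c_{n',i}(z-x)^i$ by $g_{n'}(z)$. For $i\neq m_{n'}$ the quotient has valuation at least $Y^3/2$, by \eqref{T1} and \eqref{T2}. For $i=m_{n'}$ it has the valuation of $a_{n',0}(x)$, since the polar coefficients are negligible by Theorem \ref{uniform}. So $v(\tau_{n'}(z))\leq C_1$.
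\end{proof}

\begin{cor}\label{final}
Let $z=k-1$, let $\nu$ be its class, and take $x,\mu$ as above. If $k'\equiv k\bmod(p-1)p^m$ with
\[m\geq C\big(h+E_x\min(\mu,h)\big),\]
then $k,k'$ agree up to $h$. Consequently Theorem \ref{main} holds.
\end{cor}

\begin{proof}
Let $v(\zeta-z)\geq m$ and $0\leq h'\leq h+1$. Proposition \ref{twosided} and the Schwarz lemma give
\[w_{h'}\big(F(\zeta,t)-F(z,t)\big)\geq\Phi(h')-CY^2+m-C_2h>w_{h'}(F(z,t)).\]
So the slopes $\leq h+1$ of $F(\zeta,t)$ are constant on the disc $B=\{v(\zeta-z)\geq m\}$.

Let $F_0(\zeta,t)$ be Coleman's characteristic series \cite{Col97} of $U_p$ on overconvergent cusp forms of tame level $N$, character $\chi$ and weight $u\mapsto u^2[u]_\zeta$. The classical points over $\cZ$ are Zariski dense in its zero locus. Indeed, each irreducible component is again a Fredholm hypersurface \cite[\S1.3]{CM}, so it has a point over $\cZ$. Near that point it is finite over the weight disc and has constant slope, and forms of slope less than the weight minus one are classical \cite{Col96}. By Proposition \ref{classical}(1), the zero locus of $F_0$ therefore lies in that of $\prod_{\eta^e=1}F(\zeta,\eta t)$.

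Let $h'\in(0,h+1]$ be rational and not a slope of $F(z,t)$. Then $F_0$ is a unit on the affinoid $B\times\{v(t)=-h'\}$. So it has a single dominant index, which is the same at all points of $B$. This index is the number of slopes less than $h'$. The first assertion follows.

For Theorem \ref{main} we may assume that $h$ is large. Part (1) follows from $E_x\leq C\cdot3^{\log^*x}$ and $x\leq Ch$. For part (2), fix $L\geq L_0$. Consider the weights $k=z+1$ such that
\begin{itemize}
\item no $x'$ of distance $>L$ is resonant for $(z,\rho z)$ or $(z,p\rho z)$;
\item $v(z-x')\leq\sqrt{x'}+L$ for all positive integers $x'\neq z$.
\end{itemize}
If $x=z$, then $E_x$ is bounded in terms of $L$. If $x\neq z$, then $\mu\leq C\sqrt h+L$. In both cases $E_x\min(\mu,h)=O_L(h)$.

It remains to count the exceptions $z\leq X$. A resonance of distance $\ell$ forces $d_z\equiv\pm\ell\bmod p^{\lceil\kappa\ell\rceil}$ and $\ell\leq C\lg X$. So the first condition fails $O(Xp^{-\kappa L}+\lg X)$ times. The second can only fail with $x'<z$, so it fails at most $X\sum_{x'}p^{-\sqrt{x'}-L}$ times. The upper density of the exceptions tends to $0$ as $L\to\infty$.
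\end{proof}

\begin{rem}
The only obstacle to a linear bound for all weights is the growth of $E_x$. It comes from the rare $x$ for which $d_x$ has many exponentially good $p$-adic approximations by small integers. We do not know whether the factor $3^{\log^*\lambda}$ in Theorem \ref{end} can be removed.
\end{rem}

\begin{thebibliography}{LTXZ2}

\bibitem[BC]{BC} K. Buzzard and F. Calegari, \emph{A counterexample to the Gouv\^ea--Mazur conjecture}, C. R. Math. Acad. Sci. Paris \textbf{338} (2004), 751--753.

\bibitem[BP]{BP} J. Bergdall and R. Pollack, \emph{Slopes of modular forms and the ghost conjecture}, Int. Math. Res. Not. (2019), 1125--1144.

\bibitem[CM]{CM} R. Coleman and B. Mazur, \emph{The eigencurve}, Galois representations in arithmetic algebraic geometry, London Math. Soc. Lecture Note Ser. \textbf{254}, 1998, 1--113.

\bibitem[Col96]{Col96} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. \textbf{124} (1996), 215--241.

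\bibitem[Col97]{Col97} R. Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. \textbf{127} (1997), 417--479.

\bibitem[GM]{GM} F. Gouv\^ea and B. Mazur, \emph{Families of modular eigenforms}, Math. Comp. \textbf{58} (1992), 793--805.

\bibitem[LTXZ1]{LTXZ1} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{A local analogue of the ghost conjecture of Bergdall--Pollack}, arXiv:2206.15372.

\bibitem[LTXZ2]{LTXZ2} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem[LWX]{LWX} R. Liu, D. Wan and L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. \textbf{166} (2017), 1739--1787.

\bibitem[Ren]{Ren} R. Ren, \emph{Localized Gouv\^ea--Mazur conjecture}, arXiv:2206.11577.

\bibitem[Wan]{Wan} D. Wan, \emph{Dimension variation of classical and $p$-adic spaces of modular forms}, Invent. Math. \textbf{133} (1998), 449--463.

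\bibitem[Wang]{Wang} L. Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.

\end{thebibliography}

\end{document}
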